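\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ad}{\operatorname{ad}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{$Spin(7)$-instantons from reducible connections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Non-abelian $Spin(7)$-instantons on compact manifolds with holonomy $Spin(7)$, other than those coming from the Levi-Civita connection, have been obtained by gluing, for metrics close to an orbifold.

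We prove an existence theorem which holds for every metric with holonomy $Spin(7)$: an $SU(2)$- or $SO(3)$-bundle that reduces to a circle bundle carries irreducible instantons whenever the virtual dimension of its moduli space is positive. If the manifold has a class of degree two with negative fourth power, then every compact simple Lie group is the holonomy group of an instanton.

Under the latter condition we also adapt Donaldson's cobordism argument to eight dimensions, and show that infinitely many $SU(2)$ moduli spaces are non-compact for every such metric. This produces a Cayley cycle or an instanton with non-removable singularities. The results apply to manifolds from both of Joyce's constructions.
\end{abstract}

\section{Introduction}

The subject of this article is the existence of $Spin(7)$-instantons on a compact 8-manifold when nothing is known about the metric except that its holonomy is $Spin(7)$. We give a cohomological condition which guarantees that irreducible instantons exist, and that some sequences of them degenerate.

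Compact manifolds with holonomy $Spin(7)$ were constructed by Joyce, by resolving
\begin{enumerate}
\item[(I)] quotients of $T^8$ by finite groups \cite{Jo96}, and
\item[(II)] quotients of Calabi--Yau four-orbifolds by anti-holomorphic involutions \cite{Jo99}.
\end{enumerate}
The metrics he obtains lie near the boundary of the moduli space of such metrics. Little is known about those further inside.

The $Spin(7)$-instanton equation goes back to Corrigan--Devchand--Fairlie--Nuyts \cite{CDFN} and Ward \cite{Ward}. Donaldson--Thomas \cite{DT} proposed to study its moduli spaces as one does in four dimensions. Tian \cite{Ti} showed how a sequence of solutions can degenerate: it may bubble along a Cayley current, and its limit may be singular. Transversality was treated by Mu\~noz--Shahbazi \cite{MS1}, and orientations by them \cite{MS2} and by Joyce--Upmeier \cite{JU}, among others.

Examples have come from gluing. Lewis \cite{Le} and Galdeano--Platt--Tanaka--Wang \cite{GPTW} constructed instantons on a manifold of type (I), and Tanaka \cite{Ta} on manifolds of type (II), in each case for a small resolution parameter. Walpuski \cite{Wa} proved a general gluing theorem. It requires an unobstructed Cayley submanifold and an unobstructed Fueter section, and his examples of these are again near an orbifold.

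In this article we make no use of gluing. For $0\neq\alpha\in H^2(M;\Z)$ let $L_\alpha$ be the line bundle with first Chern class $\alpha$, and put
\begin{equation}\label{eq:n}
n(\alpha)=-1+\frac{p_1(M)\alpha^2}{48}-\frac{\alpha^4}{24}.
\end{equation}
The moduli space on the $SO(3)$-bundle $\R\oplus L_\alpha$ has virtual dimension $2n(\alpha)-1$. For every metric with holonomy $Spin(7)$ we prove the following.
\begin{itemize}
\item If the virtual dimension is positive, then irreducible instantons exist, in a family of at least that dimension (Theorem \ref{th:main}).
\item Suppose that $n(ka)\to+\infty$ as $k\to\infty$, as happens if $a^4<0$. Then for all large $k$ the $SU(2)$ moduli space on $L_{ka}\oplus L_{ka}^{-1}$ has a non-compact component, on which $\max|F_A|$ takes every sufficiently large value (Theorem \ref{th:main}). So there is a Cayley cycle or a singular instanton (Corollary \ref{cor:tian}).
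\item Under the same hypothesis, every compact simple Lie group, including $E_8$, is the holonomy group of an instanton (Theorem \ref{th:groups}).
\end{itemize}
In particular, the bundles in Tanaka's example \cite[\S7]{Ta} carry irreducible instantons for every metric with holonomy $Spin(7)$, and their moduli spaces are never compact. The method gives nothing when $b^2(M)=0$, and we do not claim that our solutions are unobstructed.

The model for the proof is gauge theory on definite four-manifolds, where Donaldson \cite{Do83,Do86} and Fintushel--Stern \cite{FS} used the moduli space as a cobordism between the links of its reducible points. Walpuski \cite[\S1]{Wa} drew this comparison, and speculated about such a cobordism for $K3$-fibred $Spin(7)$-manifolds, built from the bubbling end. We start from a reducible point instead, so that no description of the ends is needed. Locally the argument is of Borsuk--Ulam type, and globally it resembles Rabinowitz's alternative in bifurcation theory \cite{Ra}.

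Section 2 contains the facts we need about the manifold and its cohomology. Section 3 recalls the deformation theory of instantons and describes the reducible ones. In Section 4 we orient the moduli spaces and define cohomology classes on them. The cobordism argument occupies Section 5. The main theorems are stated and proved in Section 6, and Section 7 applies them to manifolds of both types.

\paragraph{Notations.} Throughout, $M$ is a compact connected 8-manifold with holonomy exactly $Spin(7)$. Classes of degree eight are identified with their values on $[M]$. The dimension of a topological space is its covering dimension. For separable metric spaces this equals the inductive dimension \cite{HW}.

\section{Compact manifolds with holonomy $Spin(7)$}

We collect the consequences of full holonomy that we use, and introduce two conditions on a class in $H^2(M;\Z)$. The reference for Section 2.1 is \cite[Chapter 10]{Jo00}.

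\subsection{$Spin(7)$-manifolds}

Let $\Omega$ be the parallel four-form of $M$, and orient $M$ by $\Omega^2$. The operator $\beta\mapsto *(\Omega\wedge\beta)$ on two-forms has eigenvalues $3$ and $-1$, with eigenbundles $\Lambda^2_7$ and $\Lambda^2_{21}$. We write $\pi_7$ for the projection to $\Lambda^2_7$.

\begin{proposition}[{\cite[\S10.6]{Jo00}}]\label{pr:joyce}
The manifold $M$ is simply-connected, $\hat A(M)=1$, and every harmonic two-form is a section of $\Lambda^2_{21}$.
\end{proposition}

Thus the orientation, being the one for which $\hat A(M)=1$, is the same for all metrics with holonomy $Spin(7)$. The group $H^2(M;\Z)$ is a lattice. The form
\[
(x,y)=-xy[\Omega]
\]
is the $L^2$ inner product of harmonic representatives, so it is positive definite on $H^2(M;\R)$. In particular, $x^2=y^2$ implies $\|x\|=\|y\|$, and $x^2=0$ implies $x=0$.

\subsection{Conditions on the cohomology}

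Let $0\ne a\in H^2(M;\Z)$. By \eqref{eq:n}, $n(ka)\to+\infty$ as $k\to\infty$ if and only if
\begin{equation}\label{eq:cond}
a^4<0,\qquad\text{or}\qquad a^4=0\ \text{ and }\ p_1(M)a^2>0 .
\end{equation}
In that case $n(ka)$ grows at least quadratically in $k$.

Let $\mathcal P_d$ be the space of polynomial functions $f$ on $H^2(M;\Q)$ of degree at most $d$ with $f(-x)=(-1)^df(x)$. We call $\alpha\neq0$ \emph{separated} if $n(\alpha)\geq1$ and there is $f\in\mathcal P_{n(\alpha)-1}$ such that $f(\alpha)\neq0$, while $f(\alpha')=0$ for all integral classes $\alpha'\neq\pm\alpha$ with
\begin{equation}\label{eq:same}
\alpha'^2=\alpha^2,\qquad \alpha'\equiv\alpha \pmod 2 .
\end{equation}
Neither this condition nor \eqref{eq:cond} involves the metric.

\begin{lemma}\label{le:sep}
If $a$ satisfies \eqref{eq:cond}, then $ka$ is separated for all sufficiently large $k$.
\end{lemma}

\begin{proof}
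Choose linear coordinates $x_1,\dots,x_b$ on $H^2(M;\Q)$ which are integral on the lattice, with $x_i(a)=0$ for $i\geq2$. Fix one metric. If $\alpha'^2=(ka)^2$ then $\|\alpha'\|=k\|a\|$, so $|x_i(\alpha')|\le ck$ for an integer $c$ independent of $k$. Take $e\in\{0,1\}$ with $e\equiv n(ka)-1 \pmod 2$, and put
\[
f=x_1^e\prod_{i=2}^b\ \prod_{m=1}^{ck}(x_i^2-m^2).
\]
Then $f(ka)\neq0$. If $f(\alpha')\neq0$, then $\alpha'$ is proportional to $a$, and hence equals $\pm ka$. The degree of $f$ grows at most linearly in $k$, so it is at most $n(ka)-1$ when $k$ is large.
\end{proof}

\section{$Spin(7)$-instantons}

Section 3.1 recalls the local structure of the moduli space; see \cite[\S4.2]{DK}, \cite{MS1} and \cite[\S2]{Wa}. In Section 3.2 we specialize to reducible connections.

\subsection{Linearizations}

Let $P\to M$ be a principal bundle with compact structure group. A connection $A$ on $P$ is a \emph{$Spin(7)$-instanton}, or just an instanton, if
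\[
s(A):=\pi_7F_A=0 .
\]
Let $\cA$ be the space of $L^2_6$ connections and $\cG$ the group of $L^2_7$ gauge transformations. Then $s$ is a smooth equivariant map from $\cA$ to $\mathcal E=L^2_5(\Lambda^2_7\otimes\ad P)$. The quotient $\cB=\cA/\cG$ is separable and metrizable, and contains the moduli space $\cM=s^{-1}(0)/\cG$. Every instanton is gauge equivalent to a smooth one.

For a metric connection $A$ on any real or complex vector bundle $E$, the operator
\[
D_A=(d_A^*,\pi_7d_A):\Omega^1(E)\longrightarrow\Omega^0(E)\oplus\Omega^2_7(E)
\]
is the twisted Dirac operator from negative to positive spinors, up to normalization. Its index is $-\hat A(TM)\operatorname{ch}(E)[M]$, where $E$ is complexified if it is real. If $A$ is an instanton, the cokernel is the sum of the space of parallel sections and the \emph{obstruction space} $\operatorname{coker}\pi_7d_A$.

\paragraph{The Kuranishi model.} Let $A$ be an instanton on $P$ with stabilizer $\Gamma\subset\cG$. Let $V=\ker D_A$, and let $W\subset\mathcal E$ be the obstruction space, both for $E=\ad P$. A neighbourhood of $[A]$ in $\cB$ is the quotient by $\Gamma$ of a ball in the slice $\{b:d_A^*b=0\}$, and the stabilizer of $A+b$ is that of $b$ in $\Gamma$.

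Let $\Pi$ be the $L^2$-projection of $\mathcal E$ onto $W^\perp$. The map $b\mapsto\Pi s(A+b)$ is a submersion near $0$ in the slice. Its zero set is a graph $b=v+\phi(v)$ over a ball in $V$, with $\phi(v)\perp V$ and $\phi(0)=0$. The instantons near $A$ are given by the zeros of the smooth $\Gamma$-equivariant map
\[
\kappa(v)=s(A+v+\phi(v))\in W,\qquad \kappa(0)=0,\quad d\kappa(0)=0 .
\]
In particular, $\cM$ is locally compact.

\subsection{Reducible instantons}

\begin{lemma}\label{le:line}
Every Hermitian line bundle on $M$ carries an instanton, unique up to gauge. For the trivial bundle, the kernel and the obstruction space vanish. For $L_\alpha$ with $\alpha\neq0$, their complex dimensions differ by
\[
\dim_\C\ker D_A-\dim_\C\operatorname{coker}\pi_7d_A=n(\alpha).
\]
\end{lemma}

\begin{proof}
A connection with harmonic curvature is an instanton by Proposition \ref{pr:joyce}. If $b$ is a real one-form with $\pi_7db=0$, then $\|db\|^2=-\int db\wedge db\wedge\Omega=0$, so $b$ is exact. This gives uniqueness, and the vanishing of the untwisted kernel. The untwisted index is $-\hat A(M)=-1$, so the constants fill the cokernel. For $\alpha\ne0$ there are no parallel sections, and the index formula gives \eqref{eq:n}.
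\end{proof}

From now until the end of Section 6.2, $P=P_\alpha$ is the $SO(3)$-bundle with $\ad P=\R\oplus L_\alpha$, where $\alpha\ne0$, and $n=n(\alpha)$. Since $H^1(M;\Z_2)=0$, every gauge transformation of $P$ lifts to a section of $P\times_{\rm Ad}SU(2)$. So for $\alpha=2a$ the space $\cM$ is also the moduli space on the $SU(2)$-bundle $L_a\oplus L_a^{-1}$.

As $M$ is simply-connected and $p_1(P)=\alpha^2$ is not torsion, a connection on $P$ has holonomy $SO(3)$ or $SO(2)$. In the first case it is \emph{irreducible} and has trivial stabilizer. In the second it is \emph{reducible} and has stabilizer $SO(2)$. The irreducible connections form a Hilbert manifold $\cB^*\subset\cB$.

A reducible instanton splits $\ad P$ as $\R\oplus L_{\alpha'}$, where $\alpha'$ satisfies \eqref{eq:same}. By Lemma \ref{le:line} its gauge class, written $[A_{\alpha'}]$, is determined by $\pm\alpha'$. Since $\|\alpha'\|=\|\alpha\|$, there are finitely many such points. At each of them the summand $\R$ contributes nothing to $V$ or $W$. Hence $V$ and $W$ are complex vector spaces on which $SO(2)$ acts by scalar multiplication, and
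\begin{equation}\label{eq:VW}
\dim_\C V-\dim_\C W=n(\alpha')=n .
\end{equation}
The real index of $D_A$ on $\ad P$ is $2n-1$.

\section{Orientation and cohomology classes}

We need to count with signs, because the congruence in \eqref{eq:same} prevents classes modulo two from distinguishing the reducible points.

\subsection{Orientation}

Orientability for general structure groups is delicate \cite{MS2,JU}. For $SO(3)$ there is a direct argument.

\begin{proposition}\label{pr:or}
The action of $\cG$ preserves the orientations of the determinant line bundle $\det D_A$ over $\cA$.
\end{proposition}

\begin{proof}
Regard $\mathbf H=\R\oplus\ad P$ as a bundle of quaternion algebras. The group $\tilde\cG$ of its unit sections maps onto $\cG$. Fix a connection $A_0$. For two connections $A=A_0+b$ and $A'=A_0+b'$, define a metric connection on $\mathbf H$ by
\[
\nabla^{A,A'}x=\nabla^{A_0}x+bx-xb' .
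\]
The group $\tilde\cG\times\tilde\cG$ acts on $\mathbf H$ by $x\mapsto gxh^{-1}$, and this takes $\nabla^{A,A'}$ to $\nabla^{gA,hA'}$.

The determinant line bundle of the operators $D$ coupled to $\nabla^{A,A'}$ has two orientations, since $\cA\times\cA$ is contractible. They are permuted through a homomorphism $\epsilon:\tilde\cG\times\tilde\cG\to\{\pm1\}$. Quaternionic conjugation takes $\nabla^{A,A'}$ to $\nabla^{A',A}$, and intertwines the actions of $(g,h)$ and $(h,g)$. Therefore $\epsilon(g,1)=\epsilon(1,g)$, and so $\epsilon(g,g)=1$.

When $A=A'$ the operator is the sum of the untwisted operator, on which $(g,g)$ acts trivially, and $D_A$. The proposition follows.
\end{proof}

\subsection{Cohomology classes}

We use Donaldson's classes, as in \cite[\S5.1]{DK}. Let $\mathbf P\to\cB^*\times M$ be the universal $SO(3)$-bundle. For $\Sigma\in H_2(M;\Q)$ put
\[
\mu(\Sigma)=\tfrac12\,p_1(\mathbf P)/\Sigma\in H^2(\cB^*;\Q),\qquad u=p_1(\mathbf P)/[\mathrm{pt}]\in H^4(\cB^*;\Q).
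\]
A basis $\Sigma_1,\dots,\Sigma_b$ gives coordinates $x_1,\dots,x_b$ on $H^2(M;\Q)$. For $f\in\mathcal P_{n-1}$ define $\mu(f)\in H^{2n-2}(\cB^*;\Q)$ by replacing each monomial $x_{i_1}\cdots x_{i_d}$ of $f$ with
\[
\mu(\Sigma_{i_1})\cdots\mu(\Sigma_{i_d})\,u^{(n-1-d)/2}.
\]

A \emph{link} of $[A_{\alpha'}]$ is the image in $\cB^*$ of an $SO(2)$-equivariant embedding of the unit sphere $S^{2n-1}\subset\C^n$ in the slice ball at $A_{\alpha'}$. It is a copy of $\CP^{n-1}$.

\begin{lemma}\label{le:link}
The value of $\mu(f)$ on a link of $[A_{\alpha'}]$ is $\pm f(\alpha')$.
\end{lemma}

\begin{proof}
Over $\CP^{n-1}\times M$ we have
\[
\ad\mathbf P=S^{2n-1}\times_{SO(2)}(\R\oplus L_{\alpha'})=\R\oplus(H\boxtimes L_{\alpha'}),
\]
where $H$ is the Hopf bundle or its dual. With $h=c_1(H)$, this gives $p_1(\mathbf P)=(h+\alpha')^2$. So $\mu(\Sigma)=\langle\alpha',\Sigma\rangle h$ and $u=h^2$, whence $\mu(f)=f(\alpha')h^{n-1}$.
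\end{proof}

\section{Cobordism}

This section proves the following statement about the unperturbed moduli space. No transversality is assumed.

\begin{proposition}\label{pr:key}
Suppose $n\geq1$. Let $U\subset\cM$ be an open neighbourhood of $[A_\alpha]$ with compact closure $K$, such that $Z=K\setminus U$ contains no reducible point. Suppose that some $f\in\mathcal P_{n-1}$ has $f(\alpha)\neq0$, and $f(\alpha')=0$ for every other reducible point $[A_{\alpha'}]\in U$. Then $Z$ is non-empty and $\dim Z\geq 2n-2$.
\end{proposition}

\subsection{Perturbation}

A $\Gamma$-equivariant map from a slice to $\mathcal E$ with small support extends, by equivariance and by zero, to a smooth $\cG$-equivariant map $\sigma:\cA\to\mathcal E$. We use two kinds of such maps. In both, $\chi$ is a $\Gamma$-invariant cut-off function on the slice, equal to $1$ near $0$.
\begin{enumerate}
\item[(A)] At a reducible instanton $A$, we take $\sigma(A+b)=\chi(b)\,\ell(b_V)$. Here $b_V$ is the $L^2$-projection of $b$ to $V$, and $\ell\in\operatorname{Hom}_\C(V,W)$.
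\item[(B)] At an irreducible instanton $A$, we take $\sigma(A+b)=\chi(b)\,w$, where $w\in W$.
\end{enumerate}
Both kinds vanish at all reducible connections. For (B) the support contains none. For (A), a reducible connection in the slice is fixed by $SO(2)$, so it has $b_V=0$.

The derivative of $\sigma$ is a compact operator. Indeed, it has finite rank along the slice, and along the orbit it is the map $\zeta\mapsto[\zeta,\sigma]$ from $L^2_7$ to $L^2_5$.

\begin{lemma}\label{le:pert}
There is a linear family $\sigma_\tau$ of sums of these maps, parametrized by a finite-dimensional space $\cT$, and a compact neighbourhood $\cK$ of $\{0\}\times K$ in
\[
\cZ=\{(\tau,[A])\in\cT\times\cB: s(A)+\sigma_\tau(A)=0\},
\]
with the following property. There are arbitrarily small $\tau$ for which
\[
\cM_\tau=\{[A]:(\tau,[A])\in\operatorname{int}\cK\}
\]
is an oriented manifold of dimension $2n-1$ away from its reducible points. These points are exactly the reducible points of $K$, and near each of them $\cM_\tau$ is a cone over a link.
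\end{lemma}

\begin{proof}
Let $A_1,\dots,A_m$ represent the reducible points of $K$, with Kuranishi data $V_i,W_i,\kappa_i$. Take all perturbations of type (A) at these points, with disjoint supports. Choose a neighbourhood $O_i$ of $[A_i]$ on which $\chi=1$ and the Kuranishi model is valid. On $O_i$ the equation perturbed by these maps alone is equivalent to
\begin{equation}\label{eq:local}
\Pi s(A_i+b)=0,\qquad \kappa_i(v)+\ell_i(v)=0\qquad(v=b_{V_i}).
\end{equation}
At an irreducible solution we have $v\ne0$, so $\ell_i\mapsto\ell_i(v)$ maps onto $W_i$. Thus \eqref{eq:local} is cut out transversely there, if $\ell_i$ is counted among the variables.

The set $K\setminus\bigcup O_i$ is compact and consists of irreducible points. So finitely many spaces of perturbations of type (B) span the cokernel of $ds$ at each of its points. Let $\cT$ be the sum of all the parameter spaces chosen. The maps of type (B) vanish on smaller neighbourhoods $O_i'\subset O_i$ of the $[A_i]$, where the full equation is therefore \eqref{eq:local}.

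It follows that $(\tau,A)\mapsto s(A)+\sigma_\tau(A)$ has surjective derivative at every irreducible zero over $\bigcup O_i'$. The derivative is also surjective on the compact set $\{0\}\times(K\setminus\bigcup O_i')$, and hence near it. The map is Fredholm on each slice, so $\cZ$ is locally compact. We may therefore choose $\cK$ so that the derivative is surjective at all its irreducible points, and so that it contains no reducible instanton other than the $A_i$.

By Sard's theorem, almost every $\tau$ is a regular value of the projection from the irreducible part of $\operatorname{int}\cK$ to $\cT$. By \eqref{eq:VW}, almost every $\tau$ also has all $\ell_i$ surjective. Take a small $\tau$ with both properties. The irreducible part of $\cM_\tau$ is then a manifold, whose tangent space is the kernel of the surjective operator $D_A+d\sigma_\tau$. The linear homotopy to $D_A$ is equivariant and consists of Fredholm operators. So the dimension is $2n-1$, and Proposition \ref{pr:or} provides an orientation.

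Finally, $\kappa_i+\ell_i$ has the surjective derivative $\ell_i$ at $0$. Its zero set near $0$ is thus an equivariant graph over a ball in $\ker\ell_i\cong\C^n$. The quotient by $SO(2)$ is a cone over a link.
\end{proof}

\subsection{Proof of Proposition \ref{pr:key}}

Using a metric $d$ on $\cB$, with $d(x,\emptyset)=\infty$, put
\[
\hat U=\{x\in\cB:d(x,U)<d(x,\cM\setminus U)\}.
\]
This open set meets $\cM$ in $U$, and its closure meets $\cM$ in $K$. Let $N$ be any open neighbourhood of $Z$ in $\cB^*$. We show that $\mu(f)|_N\neq0$.

Consider the compact set $X$ of all $x$ in the closure of $\hat U$ with $(\tau,x)\in\cK$. As $\tau\to0$, any sequence of such pairs has a limit point in $\{0\}\times K$. If the points $x$ lie on $\partial\hat U$, the limit is in $\{0\}\times Z$. So we can choose $\tau$ as in Lemma \ref{le:pert} for which
\[
X\subset\cM_\tau,\qquad X\cap\partial\hat U\subset N .
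\]
Then $X\setminus N$ is a compact subset of $\cM_\tau\cap\hat U$ containing all the cone points.

Choose a compactly supported function on $\cM_\tau\cap\hat U$ which equals $1$ near $X\setminus N$ and is smooth away from the cone points. Take its superlevel set at a regular value in $(0,1)$, and remove small open cones. The result is a compact oriented $(2n-1)$-manifold in $\cB^*$. Its boundary consists of one link for each reducible point of $U$, together with a closed manifold $Y\subset N$. The class $\mu(f)$ evaluates to zero on the whole boundary, so Lemma \ref{le:link} gives
\[
\langle\mu(f),[Y]\rangle=\pm f(\alpha)\neq0 .
\]

Hence $\mu(f)|_N\neq0$. The \v Cech cohomology of the compact set $Z$ is the direct limit of the cohomology of its neighbourhoods in $\cB^*$. Therefore $\check H^{2n-2}(Z;\Q)\neq0$, which implies that $Z\ne\emptyset$ and $\dim Z\geq2n-2$. \qed

\section{Construction}

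We can now prove the main results.

\begin{theorem}\label{th:main}
Let $M$ be a compact 8-manifold with any metric of holonomy $Spin(7)$, and let $0\neq\alpha\in H^2(M;\Z)$ satisfy $n=n(\alpha)\geq1$. Let $\cM$ be the moduli space of $Spin(7)$-instantons on the $SO(3)$-bundle $\R\oplus L_\alpha$, or, if $\alpha=2a$, on the $SU(2)$-bundle $L_a\oplus L_a^{-1}$.
\begin{enumerate}
\item[(i)] The irreducible instantons in any neighbourhood of $[A_\alpha]$ form a set of dimension at least $2n-1$.
\item[(ii)] If $\alpha$ is separated, then the connected component of $[A_\alpha]$ in $\cM$ is not compact. On this component $\max_M|F_A|$ takes every value greater than $\max_M|F_{A_\alpha}|$.
\item[(iii)] If $\alpha$ is separated, then for every sufficiently large $R$ the instantons with $\max_M|F_A|=R$ are irreducible and form a set of dimension at least $2n-2$.
\end{enumerate}
If $a$ satisfies \eqref{eq:cond}, all three conclusions hold for $\alpha=ka$ whenever $k\geq k_0$, where $k_0$ is independent of the metric.
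\end{theorem}

\begin{theorem}\label{th:groups}
Suppose that some class $a\in H^2(M;\Z)$ satisfies \eqref{eq:cond}, and let $G$ be a compact connected simple Lie group. Then there are infinitely many principal $G$-bundles over $M$, each of which carries a $Spin(7)$-instanton with holonomy group $G$ for every metric of holonomy $Spin(7)$ on $M$.
\end{theorem}

Section 6.1 proves Theorem \ref{th:main}, and Section 6.2 describes the limits which it produces. Theorem \ref{th:groups} is proved in Section 6.3.

\subsection{Rank two}

For (i), let $U$ be any neighbourhood of $[A_\alpha]$ in $\cM$ which is open and so small that its closure is compact and contains no other reducible point. Proposition \ref{pr:key} applies, with $f=1$ if $n$ is odd, and with $f$ a linear form not vanishing at $\alpha$ if $n$ is even. So the boundary of every such $U$ has dimension at least $2n-2$. By the definition of inductive dimension, every neighbourhood of $[A_\alpha]$ has dimension at least $2n-1$. Removing finitely many points does not lower this dimension \cite{HW}.

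Now let $\alpha$ be separated, with polynomial $f$. The function $\Phi(A)=\max_M|F_A|$ is continuous on $\cM$. Its sublevel sets $\{\Phi\le R\}$ are compact, by Uhlenbeck's theorem \cite{Uh} and elliptic regularity.

A compact component of a locally compact Hausdorff space has a neighbourhood that is both compact and open. If the component of $[A_\alpha]$ were compact, we could take this neighbourhood as $U$ in Proposition \ref{pr:key}. Then $Z$ would be empty, a contradiction. So the component is not compact, and $\Phi$ is unbounded on it. Since the component is connected, (ii) follows.

For (iii), let $R$ exceed the values of $\Phi$ at the finitely many reducible points. Apply Proposition \ref{pr:key} to $U=\{\Phi<R\}$, for which $Z\subset\{\Phi=R\}$. The last assertion of the theorem is Lemma \ref{le:sep}. \qed

\begin{remark}
If $n(\alpha)\le0$ the virtual dimension is negative, so one cannot expect irreducible solutions that survive perturbation; compare \cite{MS1}. In the other direction, the non-compactness cannot be removed by a small change of $\Omega$. For a $Spin(7)$-structure near $\Omega$, possibly with torsion, the untwisted kernel and obstruction space still vanish. Lemma \ref{le:line} then remains true, and the proof of Theorem \ref{th:main} is unchanged.
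\end{remark}

\subsection{Degeneration}

\begin{corollary}\label{cor:tian}
Suppose that $2a$ is separated. For every metric of holonomy $Spin(7)$, there is a sequence of smooth irreducible instantons on $L_a\oplus L_a^{-1}$ for which one of the following holds.
\begin{enumerate}
\item[(a)] Its limit has a non-removable singularity.
\item[(b)] It bubbles along a non-zero closed integral Cayley current of mass at most $-a^2[\Omega]$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem \ref{th:main} there are irreducible instantons $A_i$ with $\Phi(A_i)\to\infty$. We apply Tian's compactness theorem \cite[Theorem 4.2.3]{Ti}; see \cite{NV} for the energy identity. After passing to a subsequence and changing gauge, the $A_i$ converge smoothly to an instanton $A_\infty$ outside a closed set $S$ of finite four-dimensional measure. Moreover, the Chern--Weil forms converge as currents,
\[
c_2(A_i)\longrightarrow c_2(A_\infty)+T,
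\]
where $T$ is an integer rectifiable current supported on $S$ and calibrated by $\Omega$.

Suppose that (a) fails, so that $A_\infty$ extends to a smooth instanton on some bundle over $M$. Then $c_2(A_\infty)$ is closed, and hence so is $T$. For an instanton, $8\pi^2c_2(A)\wedge\Omega$ is the energy density. Therefore the mass $T(\Omega)$ is at most $c_2(L_a\oplus L_a^{-1})[\Omega]=-a^2[\Omega]$.

If $T=0$, the energy densities converge weakly to a smooth density. We can then cover $M$ by finitely many balls such that, for large $i$, the scale-invariant energy of $A_i$ on each doubled ball is as small as we wish. The $\varepsilon$-regularity theorem \cite{Na} bounds $\Phi(A_i)$, a contradiction.
\end{proof}

The argument does not decide which of (a) and (b) occurs.

\subsection{Other structure groups}

We now prove Theorem \ref{th:groups}. We may assume that $G$ has trivial centre, since the bundles below lift to every covering group of $G$.

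\paragraph{Roots.} Fix a maximal torus $T$ with Lie algebra $\mathfrak t$, and a system of positive roots with highest root $\theta$. We call $G_2$, $F_4$ and $E_8$ the \emph{special} cases. In these, let $\Delta$ be the set of positive roots other than $\theta$, and let $T'$ be the identity component of $\ker\theta$. In all other cases let $\Delta$ be the set of all positive roots, and let $T'=T$.

Order the simple roots $\gamma_1,\dots,\gamma_r$ so that, for each $j$, the coefficient of $\gamma_j$ is at most $1$ in every root of
\[
\Delta_j=\Delta\cap\operatorname{span}(\gamma_1,\dots,\gamma_j).
\]
Such an ordering is obtained from the chains
\[
A_{r-1}\subset A_r,\quad B_{r-1}\subset B_r,\quad A_{r-1}\subset C_r,\quad A_{r-1}\subset D_r,\quad D_5\subset E_6\subset E_7 .
\]
In the special cases we take $\gamma_r$ to be the unique simple root not orthogonal to $\theta$. The other simple roots form a system $A_1$, $C_3$ or $E_7$. The coefficient of $\gamma_r$ in a root $\gamma$ is then $\langle\gamma,\theta^\vee\rangle$, and this equals $2$ only for $\gamma=\theta$. We write $SU(2)_\theta$ for the subgroup belonging to $\theta$.

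\begin{lemma}\label{le:roots}
Put $\xi=\sum_j10^{-j}\gamma_j$. If $\xi=\sum_{\gamma\in\Delta}c_\gamma\gamma$ with all $c_\gamma\geq0$, then for each $j$ there is a root $\delta_j\in\gamma_j+\sum_{i<j}\Z\gamma_i$ with $c_{\delta_j}>0$. In particular, $\delta_1,\dots,\delta_r$ form a basis of the root lattice.
\end{lemma}

\begin{proof}
Each root of $\Delta\setminus\Delta_j$ involves some $\gamma_i$ with $i>j$. Hence $\sum_{\gamma\notin\Delta_j}c_\gamma\le\sum_{i>j}10^{-i}<10^{-j}/9$. All coefficients of roots are at most $6$, so these roots contribute less than $10^{-j}$ to the coefficient of $\gamma_j$ in $\xi$. Thus $c_\gamma>0$ for some $\gamma\in\Delta_j\setminus\Delta_{j-1}$, and this root has the required form.
\end{proof}

\paragraph{The bundle.} There are only finitely many conjugacy classes of connected semisimple subgroups $H\subset G$ \cite{Ri}. Choose representatives with maximal tori $T_H\subset T$. Take a cocharacter $\lambda$ of $T'$, in the coroot lattice, such that
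\begin{itemize}
\item $\gamma(\lambda)\neq0$ for all $\gamma\in\Delta$, and
\item $\lambda$ lies in a Weyl translate of some $\mathfrak t_H$ only if all of $\mathfrak t'$ does.
\end{itemize}
These conditions exclude finitely many proper subspaces of $\mathfrak t'$. Elements of $\mathfrak t$ that are conjugate in $G$ are conjugate under the Weyl group. Hence a connected semisimple subgroup containing $\lambda(U(1))$ contains a conjugate of $T'$.

By \eqref{eq:cond}, every sufficiently large multiple of $\lambda$ satisfies $n(\gamma(\lambda)a)\geq1$ for all $\gamma\in\Delta$. Replace $\lambda$ by any such multiple, and let $P$ be the $G$-bundle induced from $L_a$ by $\lambda$. It is independent of the metric. Different multiples give different classes $p_1(\ad P)$, so there are infinitely many such bundles.

The instanton on $L_a$ induces an instanton $A_0$ on $P$ with holonomy $\lambda(U(1))$. Its stabilizer $\Gamma$ is $T\cdot SU(2)_\theta$ in the special cases, and $T$ otherwise. The bundle $\ad P$ is the sum of a trivial bundle and the line bundles $L_{\gamma(\lambda)a}$ for $\gamma\in\Delta$. By Lemma \ref{le:line},
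\[
V=\bigoplus_{\gamma\in\Delta}V_\gamma,\qquad W=\bigoplus_{\gamma\in\Delta}W_\gamma,\qquad \dim_\C V_\gamma>\dim_\C W_\gamma ,
\]
where $T$ acts on $V_\gamma$ and $W_\gamma$ by the character $\gamma$.

\paragraph{Zeros of the Kuranishi map.} For $\varepsilon>0$ put
\[
S_\varepsilon=\Big\{v\in V:\sum_{\gamma\in\Delta}|v_\gamma|^2\gamma=\varepsilon\xi\Big\}.
\]
This set is compact and shrinks to $0$ as $\varepsilon\to0$. The characters of $T$ form the root lattice, so $T$ acts freely on $S_\varepsilon$ by Lemma \ref{le:roots}. The K\"ahler quotient $X=S_\varepsilon/T$ is therefore a compact toric manifold, and $W$ defines a holomorphic vector bundle over it.

Choose complex linear surjections $\ell_\gamma:V_\gamma\to W_\gamma$. Their sum $\ell$ defines a holomorphic section of this bundle. It is transverse to zero, because $\ell$ is a submersion on $V$. Its zero set is non-empty, because $\ker\ell_{\gamma_j}\neq0$ for every $j$. The Euler class of the bundle is thus dual to a non-empty complex submanifold of a compact K\"ahler manifold, and so is non-zero.

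For small $\varepsilon$, the Kuranishi map $\kappa$ defines another section of the same bundle. Hence there is $v\in S_\varepsilon$ with $\kappa(v)=0$.

We claim that $v$ has trivial stabilizer in $\Gamma$. Only the special cases need proof. Let $\delta_1,\dots,\delta_r$ be given by Lemma \ref{le:roots}, so that $v_{\delta_j}\neq0$. Suppose that $g=tg'$ fixes $v$, with $t\in T$ and $g'\in SU(2)_\theta$. For $j<r$ the root $\delta_j$ is orthogonal to $\theta$, so $g'$ acts trivially on $V_{\delta_j}$, and $\delta_j(t)=1$. Hence $\gamma_j(t)=1$ for $j<r$, which says that $t\in SU(2)_\theta$. Thus $g\in SU(2)_\theta$.

The weights of $SU(2)_\theta$ on $V$ are $0$ and $\pm1$, so $V$ is a sum of trivial representations and copies of $\C^2$. Since $v_{\delta_r}\ne0$, the vector $v$ has a non-zero component in a copy of $\C^2$. Therefore $g=1$.

\paragraph{The holonomy.} Letting $\varepsilon\to0$, we obtain instantons $A_i\to A_0$ with trivial stabilizer. Their holonomy groups $H_i$ are connected and have trivial centralizer in $G$. So they are semisimple, and hence closed.

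After passing to a subsequence, $H_i=g_iHg_i^{-1}$ with $H$ fixed and $g_i\to g$. The holonomy around each loop converges, so $\lambda(U(1))\subset gHg^{-1}$. By the choice of $\lambda$, we may conjugate $H$ so that $T'\subset H$.

We show that $H$ has rank $r$. If not, we are in a special case and $T'$ is a maximal torus of $H$. A weight space of $T'$ in $\mathfrak g_\C$ with non-zero weight is spanned by the root vectors whose roots lie on a line parallel to $\theta$. As $\theta/2$ is not in the root lattice, this space is either a trivial representation of $SU(2)_\theta$ or a copy of $\C^2$.

Let $Y$ be a root vector of $H$. Then $[Y,\bar Y]\in\mathfrak t'_\C$ is orthogonal to $\mathfrak{su}(2)_\theta$. Equivalently, $[\zeta,Y]$ is Hermitian-orthogonal to $Y$ for all $\zeta\in\mathfrak{su}(2)_\theta$. No non-zero vector of $\C^2$ has this property. So $SU(2)_\theta$ fixes every root vector of $H$ and therefore centralizes $H$, a contradiction.

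By Borel--de Siebenthal \cite{BdS}, a closed connected subgroup of maximal rank is the identity component of the centralizer of its centre. The centre of $H$ is trivial, so $H=G$. This proves Theorem \ref{th:groups}. \qed

\section{Examples}

We check the hypotheses for one manifold of each of Joyce's two types. Both calculations use only a submanifold $D$ of codimension two, so they apply to any $M$ containing such a submanifold. In each case the orientation of $M$ agrees with the complex orientation of the normal bundle of $D$, regarded as a complex manifold.

\paragraph{A manifold of type (I).} In Joyce's first example \cite{Jo96}, \cite[\S14.2]{Jo00}, some components of the singular set have neighbourhoods $T^4/\{\pm1\}\times B^4/\{\pm1\}$. The resolution therefore contains $D=K3\times\CP^1$, with normal bundle the pull-back of $\mathcal O(-2)$.

Let $\delta$ be the Poincar\'e dual of $D$, and let $h$ be the positive generator of $H^2(\CP^1;\Z)$. Then $\delta|_D=-2h$ and $p_1(M)|_D=p_1(K3)$. Hence
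\[
\delta^4=0,\qquad p_1(M)\delta^2=96,\qquad n(k\delta)=2k^2-1 .
\]
In particular, $\delta$ satisfies \eqref{eq:cond}.

\begin{lemma}
The class $k\delta$ is separated for every $k\geq2$.
\end{lemma}

\begin{proof}
Let $\alpha'$ satisfy \eqref{eq:same} with $\alpha=k\delta$. Write $\alpha'|_D=x+mh$, where $x\in H^2(K3;\Z)$ and $m=\langle\alpha',[\CP^1]\rangle$. The integer $m$ is even. Since $\alpha'^2|_D=0$, we have $mx=0$.

If $m\ne0$, then $\alpha'|_D=-\frac m2\delta|_D$, and so $(\alpha',\delta)=-\frac m2\|\delta\|^2$. As $\|\alpha'\|=k\|\delta\|$, the Cauchy--Schwarz inequality gives $|m|\le2k$, with equality only for $\alpha'=\pm k\delta$. We may therefore take
\[
f=\prod_{j=0}^{k-1}(m^2-4j^2).
\]
This is even, of degree $2k\le2k^2-2=n(k\delta)-1$.
\end{proof}

Thus, for every $k\geq1$ and every metric of holonomy $Spin(7)$, the $SU(2)$-bundle $L_{k\delta}\oplus L_{k\delta}^{-1}$ carries a family of irreducible instantons of dimension at least $16k^2-3$. Its moduli space is not compact. The bundle has $c_2=2k^2\,\mathrm{PD}[K3]$, so this dimension matches the one in Walpuski's gluing theorem for $2k^2$ disjoint Cayley $K3$ surfaces \cite{Wa}.

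\paragraph{A manifold of type (II).} Let $M$ be the simply-connected manifold of \cite[Example 15.7.3]{Jo00}, which is the one used in \cite[\S7]{Ta}. It contains two disjoint copies $D_1,D_2$ of $\CP^3$ with normal bundle $\mathcal O(-4)$. Let $\delta_1,\delta_2$ be their Poincar\'e duals, and let $h$ be the hyperplane class. Then $\delta_i|_{D_i}=-4h$ and $p_1(M)|_{D_i}=20h^2$. Hence
\[
\delta_i^4=-64,\qquad p_1(M)\delta_i^2=-80,\qquad\delta_1\delta_2=0 .
\]
For $a=k\delta_1+\ell\delta_2\neq0$, condition \eqref{eq:cond} holds, and
\begin{equation}\label{eq:dim}
2n(2a)-1=-3+\frac{8k^2}{3}(32k^2-5)+\frac{8\ell^2}{3}(32\ell^2-5)\ \geq\ 69 .
\end{equation}
This agrees with the index formula in \cite[\S3.2]{Ta}. The number given at the end of that paper is smaller, because the two ALE contributions appear there with their complex dimensions.

\begin{lemma}
The class $2a$ is separated.
\end{lemma}

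\begin{proof}
Suppose $\alpha'^2=(2a)^2$. Restricting to $D_1$ and $D_2$ shows that, for suitable signs, $\alpha'=\pm2k\delta_1\pm2\ell\delta_2+y$ with $y|_{D_1}=y|_{D_2}=0$. Then $y\delta_i=0$, so $y^2=0$ and $y=0$.

Choose a linear form $x$ with $x(a)\neq0$. If $k\ell\neq0$, require also that $x(k\delta_1-\ell\delta_2)=0$. One of $x$ and $x^2$ is then the required polynomial.
\end{proof}

The bundles $L_a\oplus L_a^{-1}$ are those on which Tanaka constructs instantons for a small resolution parameter. By Theorem \ref{th:main}, each of them carries irreducible instantons for every metric of holonomy $Spin(7)$ on $M$, in a family of dimension at least \eqref{eq:dim}. Each of these moduli spaces is non-compact, and Corollary \ref{cor:tian} applies to it. By Theorem \ref{th:groups}, both manifolds of this section also carry instantons with any prescribed compact simple holonomy group, for every such metric.

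\end{document}
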